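# Uniform and polynomial bounds for spherical cone metrics, Toda systems and real opers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of classes of spherical cone metrics on a compact Riemann surface is bounded in terms of the genus, the number of cone points and an upper bound for the angles. The bound does not depend on the conformal structure or on the positions of the points. On a fixed pointed surface the number is at most $C(1+\max\alpha_j)^{6g-6+2n}$. We prove the corresponding bounds for the singular Toda system of every simple Lie algebra, critical parameters included. We also prove a Weyl-type upper bound for the number of opers with real monodromy. It implies the discreteness conjecture of Etingof, Frenkel and Kazhdan for every simple group.

## 1. Introduction

### 1.1. The problem and previous results

Let $X$ be a compact Riemann surface of genus $g$ and let $D=\{a_1,\dots,a_n\}\subset X$. We assume $2g-2+n>0$; the other cases follow by marking extra regular points. Consider conformal metrics of curvature $1$ with cone angle $2\pi\alpha_j>0$ at $a_j$. Two such metrics are *equivalent* if their developing maps differ by a Möbius transformation. Let $\mathcal N(X,D,\alpha)$ be the number of classes.

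On a flat torus, with $\alpha_j=2n_j+1$, this is the number of families of solutions of
$$\Delta u+e^u=8\pi\sum_j n_j\delta_{a_j}.\tag{1.1}$$
It is also the number of generalized Lamé equations with unitarizable monodromy. Kuo and Liang [KL] reduce the non-even part of this problem to the classical Lamé equation for the weights $(n_0,0,0,0,\frac12,\frac12)$. They find obstructions to such a reduction already for $(1,1,0,0,\frac12,\frac12)$. In general, Eremenko conjectured that $\mathcal N$ is finite and asked how large it can be [E2, Conjecture 1 and Question 1], [E3].

The best previous results that I know are the following.

* **Finiteness.** Eremenko [E1] treated $(g,n)=(0,4)$ and $(1,1)$. Mondello and Panov [MP] proved compactness for non-critical angles. Tan [Ta] recently proved Eremenko's finiteness conjecture by degenerating holonomy to actions on trees. He also treats uniform counting in smooth families.
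* **Bounds.** These are known in special cases, surveyed in [E2]. For (1.1) with a single source of integer weight $n_1$, Chen and Lin [CL2] proved $\mathcal N\le n_1$, extending Lin and Wang [LW]. Chen and Zhang [CZ] found the exact number for one cone point on a rectangular torus. For Toda systems there are counts in special cases, such as $SU(3)$ on tori with non-critical parameters [CL1].
* **Real opers.** Etingof, Frenkel and Kazhdan conjectured that opers with real monodromy form a discrete set [EFK, Conjecture 1.11(1)]. This was proved by Faltings for $SL_2$ [Fa] and by Dimakis and Wentworth for $SL_r$ [DW]. Wakabayashi [Wa] proved it at opers induced from $PSL_2$. The paper [DW] cites forthcoming work of Etingof, Frenkel and Kazhdan, which I have not seen.

### 1.2. New results

**Theorem A.**

1. For all $g,n,\Theta$ there is $M<\infty$ such that $\mathcal N(X,D,\alpha)\le M$ for **every** $(X,D)$ of type $(g,n)$ and every $\alpha\in(0,\Theta]^n$.
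2. For every $(X,D)$ there is $C$ such that, for all $\alpha$,
$$\mathcal N(X,D,\alpha)\le C\,(1+\max_j\alpha_j)^{6g-6+2n}.$$

Part 1 holds on the whole noncompact moduli space: cone points may collide and the surface may degenerate. For example, for all weights $(n_0,n_1,n_2,n_3,\frac12,\frac12)$ considered in [KL], the number of even and non-even families is bounded independently of the torus and of the pair $\pm p$.

Theorem A is the case $\mathfrak{sl}_2$ of a theorem on opers, which we now define. Let $\mathfrak g$ be a complex simple Lie algebra of rank $\ell$ and dimension $m$. Through the adjoint representation we view $\mathfrak g$ and its adjoint group $G$ as sets of $m\times m$ matrices. Fix a principal triple with $[h,e_1]=e_1$, $[h,f]=-f$ and $[e_1,f]=2h$. Let $e_1,\dots,e_\ell$ be a basis of the centralizer of $e_1$, with $[h,e_i]=(d_i-1)e_i$ and $2=d_1<d_2\le\dots\le d_\ell$. Put
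$$A(Q)=f+\sum_i Q_ie_i\qquad(Q\in\mathbb C^\ell).$$

An *oper* $q$ on $X\setminus D$ is given in each local coordinate $z$ by a holomorphic system $dY/dz=A(q(z))Y$. Under a change of coordinate $z=\varphi(w)$, these systems are related by
$$\tilde q_1=q_1\varphi'^2-\tfrac12\{\varphi,w\},\qquad \tilde q_i=q_i\varphi'^{d_i}\ \ (i>1),\qquad \tilde Y=\exp\Big(-\frac{\varphi''}{2\varphi'}e_1\Big)\varphi'^{\,h}\,Y.\tag{1.2}$$
Here $\{\varphi,w\}$ is the Schwarzian derivative; see [Fr, §4.2].

We consider only *Fuchsian* opers: in a coordinate centered at $a_j$,
$$q_i=\kappa_{ji}z^{-d_i}+O(z^{1-d_i}).$$
The *local data* $\kappa=(\kappa_{ji})$ do not depend on the coordinates. Put $|\kappa|=\max|\kappa_{ji}|^{1/d_i}$. By Riemann–Roch, the opers with local data $\kappa$ form an affine space $\mathrm{Op}(X,D,\kappa)$ over
$$\mathcal H=\bigoplus_iH^0\big(X,K_X^{d_i}((d_i-1)D)\big),\qquad N:=\dim\mathcal H=(g-1)m+\tfrac12n(m-\ell).$$
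Fix $q^0\in \mathrm{Op}(X,D,0)$ and norms on the spaces $H^0(X,K_X^{d_i}(d_iD))$. Put $\|q\|=\max_i\|q_i-q_i^0\|^{1/d_i}$.

Call $q$ *unitary* if its monodromy preserves a positive definite Hermitian form. Call $q$ *real* if its monodromy representation is conjugate in $GL_m(\mathbb C)$ to its complex conjugate. An oper with monodromy in any real form of $G$ is real. In particular, unitary opers are real.

**Theorem B.** Let $\mathfrak g$ be any complex simple Lie algebra.

1. For all $g,n,\Theta$ there is $M<\infty$ such that $\mathrm{Op}(X,D,\kappa)$ contains at most $M$ unitary opers, for every $(X,D)$ of type $(g,n)$ and every $|\kappa|\le\Theta$.
2. For every $(X,D)$ there is $C$ such that, for all $\kappa$, the space $\mathrm{Op}(X,D,\kappa)$ contains at most $C(1+|\kappa|)^{2N}$ unitary opers.

**Theorem C.** For every $\mathfrak g$ and $(X,D)$ there is $C$ such that, for all $\kappa$ and all $T\ge1+|\kappa|$,
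$$\#\{q\in\mathrm{Op}(X,D,\kappa):\ q\text{ is real},\ \|q\|\le T\}\le C\,T^{2N}.$$
In particular, the real opers form a closed discrete set, and [EFK, Conjecture 1.11(1)] holds for every simple group.

Finally, let $(c_{ik})$ be the Cartan matrix of $\mathfrak g$ and let $\gamma_{ji}>-1$. A solution of the *singular Toda system* is an $\ell$-tuple of conformal metrics $e^{u_i}|dz|^2$ on $X\setminus D$ satisfying
$$\partial_z\partial_{\bar z}u_i+\sum_kc_{ik}e^{u_k}=0,\qquad u_i=2\gamma_{ji}\log|z|+O(1)\ \text{ at }a_j.\tag{1.3}$$

**Corollary D.** The solutions of (1.3) form finitely many families. Each family is parametrized by the fixed set of a compact subgroup of $G$ in the symmetric space of $G$. The number of families is bounded in terms of $\mathfrak g,g,n$ and an upper bound for the $\gamma_{ji}$ alone. It is also at most $C(\mathfrak g,X,D)(1+\max|\gamma_{ji}|)^{2N}$.

To my knowledge, in higher rank even the finiteness in Theorem B and Corollary D is new.

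**Sharpness and limits.** The exponent in Theorem C is optimal for $\mathfrak{sl}_2$ on closed surfaces. Indeed, grafting along multicurves gives at least $cT^{6g-6}$ real opers of norm at most $T$, by [Tg] and [Du]. In Theorem A(2) the true growth is polynomial: on a very general pointed sphere, the angles $(\frac12,\frac12,\frac12,k,\dots,k)$ with $k\in\mathbb N$ give $k^{n-3}$ classes [E2, Theorem 10]. I do not determine the optimal exponent there. The constants are not effective, and I do not obtain a single bound that is both uniform and polynomial.

### 1.3. Method

We complexify the reality condition by comparing the monodromy of one oper with the conjugate monodromy of another, as Baba [Ba] and Tan [Ta] do for $\mathfrak{sl}_2$. In place of trees we use exterior powers of an intertwiner and the maximum principle (§§2–3). This works in every rank and gives an exponential lower bound. A Monge–Ampère estimate turns that bound into a count (§4). For uniformity, we bound unitary opers over the Deligne–Mumford compactification (§5) and show that they form a definable set in an o-minimal structure (§6).

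Matrix norms are operator norms. Put $t\cdot Q=(t^{d_i}Q_i)_i$. Then
$$t^{-h}A(t\cdot Q)\,t^{h}=t\,A(Q).\tag{1.4}$$
Hence the eigenvalues of $A(Q)$ are $O(\max|Q_i|^{1/d_i})$. We also use Kostant's theorem [Ko]: *$A(Q)$ is nilpotent only if $Q=0$.*

## 2. Two local lemmas

A point is *ordinary* for a holomorphic matrix function if the number of distinct eigenvalues is constant near it. Near such a point the eigenvalues are holomorphic, and any two are either identical or nowhere equal.

The first lemma is a weak form of the classical WKB theorem that allows repeated eigenvalues.

**Lemma 2.1.** Let $t_\nu\to+\infty$, and let $A_\nu\to A$ uniformly near $0$ be holomorphic $m\times m$ matrices. Suppose $0$ is ordinary for $A$, with eigenvalues $\lambda_1,\dots,\lambda_m$. Put $\Lambda_i(z)=\int_0^z\lambda_i$ and $\Lambda=\operatorname{diag}(\Lambda_i)$. Then on a fixed neighborhood $U$ of $0$, for large $\nu$, the system $Y'=t_\nu A_\nu Y$ has a fundamental solution
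$$\Gamma_\nu e^{t_\nu\Lambda}\qquad\text{with}\qquad\sup_U\|\Gamma_\nu^{\pm1}\|\le e^{o(t_\nu)}.$$

*Proof.* A meromorphic eigenvector of $A$ can be multiplied by a power of $z$ to become holomorphic and nonzero at $0$. By induction, $A$ can be triangularized holomorphically near $0$. This gauge transformation conjugates $A_\nu$ and adds $O(1/t_\nu)$. So we may assume that $A$ is upper triangular, with diagonal $(\lambda_i)$.

Put $\delta=(\sup\|A_\nu-A\|+1/t_\nu)^{1/m}$. Apply the constant gauge transformation $\operatorname{diag}(\delta,\dots,\delta^m)$, which multiplies the $(j,k)$ entry by $\delta^{k-j}$. This matrix and its inverse have norm at most $t_\nu$. We may therefore assume
$$A_\nu=\operatorname{diag}(\lambda_i)+R_\nu,\qquad \sup\|R_\nu\|\le\varepsilon_\nu^2,\qquad 0<\varepsilon_\nu\to0.$$
We now drop the index $\nu$.

Rotate $z$ so that $\operatorname{Re}(\lambda_j-\lambda_i)(0)\neq0$ whenever $\lambda_j\not\equiv\lambda_i$. Let $U$ be the open rhombus with vertices $\pm r$ and $\pm\sqrt{-1}\,r'$, where $0<r'\ll r\ll1$. Write $\Lambda_{ji}=\Lambda_j-\Lambda_i$. There is $c>0$ such that, whenever $\lambda_j\not\equiv\lambda_i$, one of the vertices $b_{ji}=\pm r$ satisfies
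$$\operatorname{Re}\big(\Lambda_{ji}(z)-\Lambda_{ji}(\zeta)\big)\le-c|z-\zeta|\qquad(z\in U,\ \zeta\in[b_{ji},z]).$$
If $\lambda_j\equiv\lambda_i$, put $b_{ji}=0$.

Give the bounded holomorphic matrix functions on $U$ the norm $\sup_U e^{-\varepsilon t|z|}\|\Gamma(z)\|$, and define
$$(\mathcal K\Gamma)_{ji}(z)=t\int_{b_{ji}}^ze^{t(\Lambda_{ji}(z)-\Lambda_{ji}(\zeta))}(R\Gamma)_{ji}(\zeta)\,d\zeta .$$
Suppose $\Gamma$ has norm $1$. If $\lambda_j\equiv\lambda_i$, this entry is at most $\varepsilon e^{\varepsilon t|z|}$ in modulus. Otherwise it is at most $\varepsilon^2(c-\varepsilon)^{-1}e^{\varepsilon t|z|}$, since $|\zeta|\le|z|+|z-\zeta|$. Thus $\|\mathcal K\|=O(\varepsilon)$.

The equation $\Gamma=I+\mathcal K\Gamma$ therefore has a solution with $\Gamma(0)=I+O(\varepsilon)$ and $\sup_U\|\Gamma\|\le e^{o(t)}$. Differentiation shows that $\Gamma e^{t\Lambda}$ solves the system. By Liouville's formula,
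$$\det\Gamma(z)=\det\Gamma(0)\exp\Big(t\int_0^z\operatorname{tr}R\Big).$$
Cramer's rule now gives the bound on $\Gamma^{-1}$. ∎

**Lemma 2.2.** Let $A_\nu\to A$ and $B_\nu\to B$ both satisfy the hypotheses of Lemma 2.1. Let $\mu_j$ be the eigenvalues of $B$ and $M_j=\int_0^z\mu_j$. Let $Y_\nu$ and $W_\nu$ be any fundamental solutions of $Y'=t_\nu A_\nu Y$ and $W'=t_\nu B_\nu W$, and put $F_\nu=Y_\nu\overline{W_\nu}^{\,-1}$. Suppose that, for $k=1,\dots,m$,
$$\frac1{t_\nu}\log\frac{\|\wedge^kF_\nu(z)\|}{\|\wedge^kF_\nu(0)\|}\longrightarrow u_k(z)\quad\text{near }0.$$

(a) Near $0$, $u_k$ is the maximum of finitely many functions of the form
$$\mathrm{const}+\operatorname{Re}\Big(\sum_{i\in I}\Lambda_i-\sum_{j\in J}M_j\Big),\qquad |I|=|J|=k.$$

(b) If $u_k\le0$ near $0$ for all $k$, then $A$ and $B$ have the same characteristic polynomial near $0$.

*Proof.* By Lemma 2.1,
$$F_\nu=\Gamma_\nu\, e^{t_\nu\Lambda}\,C_\nu\, e^{-t_\nu\overline M}\,\tilde\Gamma_\nu ,$$
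where $M=\operatorname{diag}(M_j)$, the matrix $C_\nu$ is constant and invertible, and $\Gamma_\nu^{\pm1},\tilde\Gamma_\nu^{\pm1}$ have norm at most $e^{o(t_\nu)}$.

Let $C_\nu^{IJ}$ denote the minors of $C_\nu$. Pass to a subsequence along which all the limits
$$c_{IJ}=\lim_\nu t_\nu^{-1}\log\big(|C_\nu^{IJ}|/\|\wedge^{k}C_\nu\|\big)\in[-\infty,0],\qquad |I|=|J|=k,$$
exist. Then
$$u_k=\max_{|I|=|J|=k}\Big[c_{IJ}+\operatorname{Re}\Big(\sum_{i\in I}\Lambda_i-\sum_{j\in J}M_j\Big)\Big],\tag{2.1}$$
which proves (a).

For (b), apply Gaussian elimination to $C_\nu$, always taking an entry of largest modulus as pivot. Along a subsequence the row and column permutations are fixed, and we absorb them by renumbering the $\lambda_i$ and the $\mu_j$. Then
$$C_\nu=C_-\operatorname{diag}(p_1,\dots,p_m)\,C_+ .$$
Here $C_-$ and $C_+$ are lower and upper unipotent, their entries have modulus at most $1$, and $|p_{i+1}|\le2|p_i|$. Hence $\|\wedge^kC_\nu\|\le C(m)|p_1\cdots p_k|$.

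The product $p_1\cdots p_k$ is the leading $k\times k$ minor of $C_\nu$. So $c_{IJ}=0$ for $I=J=\{1,\dots,k\}$. By (2.1), the harmonic function $\operatorname{Re}\sum_{i\le k}(\Lambda_i-M_i)$ is nonpositive near $0$. It vanishes at $0$, so it vanishes identically. This holds for every $k$, and therefore $\lambda_k=\mu_k$ for every $k$. ∎

## 3. Exponential separation of monodromies

Fix $(X,D)$ and a nonzero meromorphic $1$-form $\phi$. Let $S$ be a finite set containing $D$ and the zeros and poles of $\phi$. Local primitives of $\phi$ form an atlas on $X\setminus S$ whose transition maps are translations. By (1.2), in this atlas an oper is a single system
$$dY=A(Q)\,Y\phi,\tag{3.1}$$
where the $Q_i$ are meromorphic functions on $X$, holomorphic off $S$.

Choose $\eta_i(\kappa)\in H^0(X,K_X^{d_i}(d_iD))$ with leading coefficients $(\kappa_{ji})_j$, depending linearly on them. For $T\ge1$, parametrize $\mathrm{Op}(X,D,\kappa)$ by
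$$q=q^0+\eta(\kappa)+T\cdot\theta,\qquad\theta\in\mathcal H.\tag{3.2}$$
By (1.4), the constant gauge transformation $T^{-h}$ turns (3.1) into
$$dY=T\,A_{T,\kappa,\theta}\,Y\phi,\qquad A_{T,\kappa,\theta}=A(T^{-1}\cdot Q).\tag{3.3}$$
As $(1+|\kappa|)/T\to0$, we have, locally uniformly,
$$A_{T,\kappa,\theta}\longrightarrow A_\theta:=A\big((\theta_i/\phi^{d_i})_i\big).$$

Fix a point $x_0$ of the universal cover of $X\setminus S$ and generators $\gamma_1,\dots,\gamma_r$ of the deck group. Let $Y$ solve (3.3) with $Y(x_0)=I$, and write $Y(\gamma_jx)=Y(x)\rho_j$. The tuple $\rho_{T,\kappa}(\theta)=(\rho_j)_j$ is an entire function of $\theta$. Suppose $|\kappa|\le T$, and let $\theta$ and $x$ range over compact sets. Gronwall's inequality gives
$$\|Y(x)^{\pm1}\|\le e^{CT},\qquad\|\rho_j^{\pm1}\|\le e^{CT}.\tag{3.4}$$

Let $\mathcal V$ be the closure of the set of pairs of simultaneously conjugate $r$-tuples of $m\times m$ matrices. By Chevalley's theorem, $\mathcal V$ is the zero set of a complex polynomial map $P$. The Hörmander–Łojasiewicz inequality [Hö] gives $a,b,c>0$ such that
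$$|P(v)|\ge c\,\operatorname{dist}(v,\mathcal V)^a(1+|v|)^{-b}\quad\text{for all }v.\tag{3.5}$$
Define
$$\mathcal E_{T,\kappa}(\theta,\theta')=P\big(\rho_{T,\kappa}(\theta),\overline{\rho_{T,\kappa}(\theta')}\big).$$
This is an entire map on $\mathcal H\times\overline{\mathcal H}\cong\mathbb C^{2N}$, where $\overline{\mathcal H}$ has the conjugate complex structure. It vanishes at $(\theta,\theta)$ whenever the oper (3.2) is real.

Let $L\subset\mathcal H\times\overline{\mathcal H}$ be the closed set of pairs for which $A_\theta$ and $A_{\theta'}$ have the same characteristic polynomial.

**Proposition 3.1.** For every compact set $K'$ disjoint from $L$ there is $C_1\ge1$ such that
$$|\mathcal E_{T,\kappa}|\ge e^{-C_1T}\ \text{ on }K'\qquad\text{whenever }T\ge C_1(1+|\kappa|).$$

*Proof.* Suppose not. Then there are $T_\nu\ge\nu(1+|\kappa_\nu|)$ and points $(\theta_\nu,\theta_\nu')\to(\theta,\theta')\in K'$ at which $|\mathcal E_{T_\nu,\kappa_\nu}|<e^{-\nu T_\nu}$. Let $Y_\nu,W_\nu$ be the two normalized solutions, and $\rho_\nu,\rho'_\nu$ their monodromy tuples.

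By (3.4) and (3.5), there are tuples $\sigma_\nu,\sigma_\nu'$, invertible matrices $C_\nu$ and numbers $k_\nu\to\infty$ with
$$\sigma_{\nu,j}C_\nu=C_\nu\sigma'_{\nu,j},\qquad\|\sigma_{\nu,j}-\rho_{\nu,j}\|+\|\sigma'_{\nu,j}-\overline{\rho'_{\nu,j}}\|\le e^{-k_\nu T_\nu}.$$
By (3.4), the matrices $\sigma_{\nu,j}$ are invertible for large $\nu$. Put $F_\nu=Y_\nu C_\nu\overline{W_\nu}^{\,-1}$. Omitting $\nu$, we have
$$F\circ\gamma_j=\big(Y\rho_j\sigma_j^{-1}Y^{-1}\big)\;F\;\big(\overline W\sigma_j'\,\overline{\rho_j'}^{\,-1}\overline W^{-1}\big).\tag{3.6}$$
By (3.4), both outer factors tend to $I$ locally uniformly.

Consider the functions
$$T_\nu^{-1}\log\big(\|\wedge^kF_\nu\|/\|\wedge^kF_\nu(x_0)\|\big).$$
They are locally equi-Lipschitz, because transport by (3.3) along a path of length $l$ in a compact set has norm at most $e^{CT_\nu l}$. Along a subsequence they converge locally uniformly to functions $u_k$. By (3.6), each $u_k$ descends to $X\setminus S$.

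Let $S'$ consist of $S$ and the points that are not ordinary for $A_\theta$ or $A_{\theta'}$. It is finite, since the characteristic polynomials have coefficients meromorphic on $X$. By Lemma 2.2(a), $u_k$ is subharmonic on $X\setminus S'$. The same lemma and the eigenvalue bound after (1.4) give the local Lipschitz bound
$$|du_k|\le C\max_i\big(|\theta_i|^{1/d_i}+|\theta_i'|^{1/d_i}\big).$$
The differentials $\theta_i,\theta_i'$ have poles of order at most $d_i-1$. So near each point of $S'$ the right side is $O(|z|^{-1+1/d_\ell})|dz|$, which is integrable along radii. Thus $u_k$ is bounded. It therefore extends subharmonically to $X$ and is constant.

Lemma 2.2(b) and analytic continuation give $(\theta,\theta')\in L$. This contradicts $K'\cap L=\emptyset$. ∎

## 4. Counting zeros: proof of Theorem C

The next lemma is a variant of the Chern–Levine–Nirenberg inequality, in the spirit of the Oka inequality of Fornæss and Sibony [FS].

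**Lemma 4.1.** Let $p\geq 1$ and let $L\subset\mathbb C^p$ be closed. Suppose there is a pluriharmonic function $\psi$ on $\mathbb C^p$ such that $L\cap\{\psi\le c\}$ is compact for every $c$. Let $K_0$ be compact. Then there are a constant $C$ and compact sets $K$ and $K'\subset K\setminus L$ with the following property. If $R\ge1$ and $\mathcal E$ is a vector-valued entire map with
$$|\mathcal E|\le e^R\ \text{ on }K,\qquad|\mathcal E|\ge e^{-R}\ \text{ on }K',$$
then $\mathcal E$ has at most $CR^p$ zeros in $K_0$.

*Proof.* We first show that for each compact set $Z$ there is a smooth, compactly supported $\chi\ge0$ that is at least $1$ on $Z$ and plurisubharmonic near $L$. Choose a smooth convex function $\vartheta\ge0$ that vanishes on some half-line $[c,\infty)$ and has $\vartheta(\psi)\ge1$ on $Z$. Multiply $\vartheta(\psi)$ by a cutoff equal to $1$ near $Z\cup(L\cap\{\psi\le c\})$. Near each point of $L$, the product is either $\vartheta(\psi)$ or $0$, as required.

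Let $K_1$ be a compact neighborhood of $K_0$. For $j=1,\dots,p$, choose such a function $\chi_j$ for $Z=K_j$, and put $K_{j+1}=\operatorname{supp}\chi_j$. Let $K=K_{p+1}$. Let $K'$ be the closure of the set where some $dd^c\chi_j$ fails to be nonnegative. Then $K'\subset K\setminus L$.

Let $x_1,\dots,x_k$ be distinct zeros of $\mathcal E$ in $K_0$; we do not assume they are isolated. Choose $\varepsilon>0$ with $\varepsilon\prod_i|x-x_i|^2\le1$ on $K$. For $0<\delta\le1$ put
$$u=\log\Big(|\mathcal E|^2+\varepsilon\prod_i|x-x_i|^2+\delta^2\Big)-2R-\log3 .$$
The argument of the logarithm is a sum of squared moduli of holomorphic functions, so $u$ is smooth and plurisubharmonic. Also $u\le0$ on $K$ and $u\ge-6R$ on $K'$.

Let $\beta=dd^c|x|^2$ and $\Omega_j=(dd^cu)^{p-j}\wedge\beta^{j-1}$. By Stokes' theorem,
$$\int_{K_j}dd^cu\wedge\Omega_j\le\int\chi_j\,dd^cu\wedge\Omega_j=\int u\,dd^c\chi_j\wedge\Omega_j\le CR\int_{K_{j+1}}\beta\wedge\Omega_j .$$
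The last step holds because $u\,dd^c\chi_j\wedge\Omega_j\le0$ off $K'$, while $|u|\le6R$ on $K'$. Chaining these $p$ inequalities gives
$$\int_{K_1}(dd^cu)^p\le CR^p,\tag{4.1}$$
with $C$ independent of $\mathcal E,k,\varepsilon,\delta$.

Now let $\delta\to0$. Up to additive constants, $u(x_i+\delta y)$ converges in $C^\infty_{\rm loc}$ to $\log(1+H_i(y))$, where $H_i$ is a positive definite Hermitian form. By a linear change of variables, the total Monge–Ampère mass of this limit is a constant $v_p>0$ depending only on $p$. Hence the lower limit of the left side of (4.1) is at least $kv_p$, and $k\le CR^p/v_p$. ∎

*Proof of Theorem C.* We may assume $N\ge1$. For $1\le k\le m$ put $\xi_k(\theta)=\operatorname{tr}A_\theta^k$. This is a polynomial map from $\mathcal H$ to a finite-dimensional space of meromorphic functions, which we equip with a Hermitian product.

By (1.4), $\xi_k(t\cdot\theta)=t^k\xi_k(\theta)$. By Kostant's theorem, the $\xi_k$ vanish simultaneously only at $\theta=0$. Hence $\sum_k\|\xi_k(\theta)\|^2\to\infty$ as $\theta\to\infty$. The function
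$$\psi(\theta,\theta')=\operatorname{Re}\sum_k\langle\xi_k(\theta),\xi_k(\theta')\rangle$$
is pluriharmonic on $\mathcal H\times\overline{\mathcal H}$. On $L$ it equals both $\sum\|\xi_k(\theta)\|^2$ and $\sum\|\xi_k(\theta')\|^2$. So Lemma 4.1 applies with $p=2N$.

There is a fixed ball $\mathcal H_0\subset\mathcal H$ that contains the parameter $\theta$ of (3.2) whenever $\|q\|\le T$ and $|\kappa|\le T$. Take $K_0=\mathcal H_0\times\mathcal H_0$, with $\mathcal H_0$ closed. Let $K,K'$ be given by Lemma 4.1, and $C_1$ by Proposition 3.1.

If $T\ge C_1(1+|\kappa|)$, then (3.4) and Proposition 3.1 show that $\mathcal E_{T,\kappa}$ satisfies the hypotheses of Lemma 4.1 with $R=O(T)$. Distinct real opers with $\|q\|\le T$ give distinct zeros $(\theta,\theta)\in K_0$, so there are $O(T^{2N})$ of them. For general $T\ge1+|\kappa|$, apply this bound with $C_1T$ in place of $T$. ∎

## 5. An a priori bound near stable curves

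### 5.1. Coordinates

We use the following standard facts [ACG, Chapters X–XII].

* A stable pointed curve $(X_0,D_0)$ has a Kuranishi family $\pi:\mathcal X\to\mathbb B$ over a polydisc centered at $0$, with marked sections $D$.
* Near each node, $\mathcal X$ has the form $xy=s(b)$ with $s$ holomorphic and $s(0)=0$. There the relative dualizing sheaf $\omega$ is generated by $dx/x$.
* If a line bundle on $\mathcal X$ has vanishing $H^1$ on $X_0$, its direct image is free near $0$ and commutes with base change.
* The space $\overline{\mathcal M}_{g,n}$ is compact. So if we choose one such base, however small, for each stable curve, finitely many of them cover it.

We shrink $\mathbb B$ freely. Let $\mathbb B^*$ be the set of $b$ for which $X_b$ is smooth.

Add disjoint sections through smooth points to obtain $D'\supset D$ such that $\omega(D')|_{X_0}$ is very ample and has vanishing $H^1$. A general section of this bundle has simple zeros, away from the nodes and from $D'$. Extend it to a section $\phi$ of $\omega(D')$ on $\mathcal X$. Let $S$ be the union of $D'$ and the zero divisor of $\phi$. It is a disjoint union of sections. On each fiber, the form $\phi$ has order $\pm1$ at the points of $S$. It generates $\omega$ on $\mathcal X\setminus S$, including at the nodes.

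Let $b\in\mathbb B^*$. The Schwarzian of a primitive of $\phi$ has double poles on $S_b$. So by (1.2), Fuchsian opers on $(X_b,S_b)$ are exactly the systems (3.1) with
$$Q_i\phi^{d_i}\in H^0\big(X_b,\omega(S)^{d_i}\big).$$
By duality, $H^1(X_0,\omega(S)^{d_i})=0$. Choose frames of the bundles $\pi_*(\omega(S)^{d_i})$, and let $c_i$ be the coordinate vector of $Q_i\phi^{d_i}$. Put $c=(c_i)_i$ and $|c|=\max\|c_i\|^{1/d_i}$.

Each $Q_i$ is then linear in $c_i$ and holomorphic on $\mathcal X\setminus S$. The local data along $S$ form a function $\kappa(b,c)$ that is holomorphic for all $b\in\mathbb B$. An oper on $(X_b,D_b)$ is also an oper on $(X_b,S_b)$, with local data zero at the added points. This does not affect unitarity.

Let $\mathcal U$ be the set of pairs $(b,c)$, with $b\in\mathbb B^*$, whose oper is unitary.

### 5.2. The bound

**Lemma 5.1.** Let $z$ be a coordinate centered at a point of $S_b$. In sectors, every solution of (3.1) is $O(|z|^{-C(1+|\kappa|)})$ as $z\to0$. The constant $C$ in the exponent depends only on $\mathfrak g$.

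*Proof.* Let $Y$ solve the system in the coordinate $z$, and put $t=1+|\kappa|$. Then $\hat Y=(z/t)^hY$ satisfies
$$z\,\hat Y'=\big(h+t\,A((z/t)\cdot q(z))\big)\hat Y .$$
Near $z=0$ this coefficient matrix has norm at most $Ct$, and Gronwall's inequality gives the bound for $Y$. Since $\phi$ has order $\pm1$, the gauge transformation (1.2) to the system (3.1) has a pole of order bounded in terms of $\mathfrak g$. ∎

**Proposition 5.2.** After shrinking $\mathbb B$, there is $C$ such that $|c|\le C(1+|\kappa(b,c)|)$ on $\mathcal U$.

*Proof.* Suppose not. Then there are $(b_\nu,c_\nu)\in\mathcal U$ with $b_\nu\to0$ and $t_\nu:=|c_\nu|\ge\nu(1+|\kappa_\nu|)$. We may assume $t_\nu^{-1}\cdot c_\nu\to c\ne0$.

The functions $Q_i$ defined by $c$ on $X_0$ are not all zero. By Kostant's theorem, there is a smooth point $x_0\in X_0\setminus S$ that is ordinary for $A(Q)$ and at which $A(Q)$ is not nilpotent. A fiberwise primitive $z$ of $\phi$ identifies a neighborhood of $x_0$ in $\mathcal X$ with $U\times\mathbb B$, where $U$ is a small disc centered at $0$.

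After the gauge transformation $t_\nu^{-h}$, our systems take the form $dY=t_\nu A_\nu Y\phi$, with $A_\nu\to A(Q)$ uniformly on $U$. Choose fundamental solutions $Y_\nu$ whose monodromy matrices are unitary. The functions
$$u_{k,\nu}=t_\nu^{-1}\log\big(\|\wedge^kY_\nu\|/\|\wedge^kY_\nu(0)\|\big)$$
are single-valued and subharmonic on all of $X_{b_\nu}\setminus S$. So is $v=\max(u_{k,\nu},0)$.

Let $w$ be a coordinate centered at a point of $S_{b_\nu}$. By Lemma 5.1, $v+\varepsilon_\nu\log|w|$ is bounded above near that point, where $\varepsilon_\nu=C(1+|\kappa_\nu|)/t_\nu\to0$. It therefore extends subharmonically across the point. Thus $\Delta v$ is a measure on $X_{b_\nu}$ that is nonnegative off $S$, and each of its atoms on $S$ is at least $-2\pi\varepsilon_\nu$. Its total mass is zero. Hence
$$\int_U\Delta\max(u_{k,\nu},0)\le2\pi\varepsilon_\nu\,\#S_0\longrightarrow0 .$$

On $U$ the functions $u_{k,\nu}$ are equi-Lipschitz, so along a subsequence they converge uniformly to functions $u_k$. By the last estimate, $\max(u_k,0)$ is harmonic. It is nonnegative and vanishes at $0$, so it is zero. Thus $u_k\le0$ for all $k$.

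Lemma 2.2(b), with $B_\nu=0$ and $W_\nu=I$, shows that $A(Q)$ is nilpotent near $x_0$. This is a contradiction. ∎

*Proof of Theorem B(2).* Apply Proposition 5.2 with $X_0=X$ and $b=0$. The quantities $1+|c|$ and $1+\|q\|$ are comparable, so every unitary oper satisfies $\|q\|\le C(1+|\kappa|)$. Unitary opers are real, and Theorem C gives the bound. ∎

## 6. Uniformity over moduli space

Call a set *definable* if it is definable in $\mathbb R_{\rm an,exp}$. Such sets are built by Boolean operations and projections from polynomials, the real exponential function, and restrictions of real-analytic functions to compact boxes. This structure is o-minimal [DM]. We need the following consequence [vdD, Chapter 3]:

> If every member of a definable family of sets is finite, their cardinalities are bounded.

Its use near a boundary divisor is modeled on its use for period maps [BKT]. The key point is that transport across a thin neck involves powers $|s|^\lambda$, and for unitary opers the exponents $\lambda$ are real. We first prove a Poincaré–Dulac normal form with parameters.

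**Lemma 6.1.** Let $\mathsf A(x,y,p)$ be a holomorphic matrix near $(0,0,p_0)$. After rescaling $x$ and $y$ by a constant, there exist the following, for $|x|,|y|,|s|<2$ and $p$ near $p_0$:

* an invertible holomorphic matrix $\Phi(x,y,p)$;
* a holomorphic matrix $R(s,p)$;
* a constant diagonalizable matrix $J$ with integer eigenvalues.

For each fixed $s$ and $p$, the matrix
$$Y=\Phi(x,s/x,p)\,x^J\,x^{R(s,p)}$$
solves $x\,dY/dx=\mathsf A(x,s/x,p)\,Y$.

*Proof.* Let $A_0=\mathsf A(0,0,p_0)$. Let $J$ act by $\lfloor\operatorname{Re}\lambda\rfloor$ on the generalized $\lambda$-eigenspace of $A_0$.

Let $\mathcal R$ be the Banach algebra of matrix series $v=\sum_{i,j\ge0} v_{ij}x^iy^j$ with $\sum2^{i+j}\|v_{ij}\|<\infty$. After rescaling and restricting $p$, the map $p\mapsto\mathsf A(\cdot,\cdot,p)\in\mathcal R$ is holomorphic and as close to $A_0$ as we wish.

Decompose $\mathcal R=\mathcal R_0\oplus\mathcal R_1$ as follows. In $\mathcal R_0$, each $v_{ij}$ lies in the $(i-j)$-eigenspace of $\operatorname{ad}J$. In $\mathcal R_1$, it lies in the sum of the other eigenspaces. Note that $A_0\in\mathcal R_0$.

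Put $\delta=x\partial_x-y\partial_y$. The operator $\delta-\operatorname{ad}A_0$ acts on the $(i,j)$ coefficient by $i-j-\operatorname{ad}A_0$. If $\lambda-\lambda'=i-j$, then also $\lfloor\operatorname{Re}\lambda\rfloor-\lfloor\operatorname{Re}\lambda'\rfloor=i-j$. So this operator is invertible on the coefficients allowed in $\mathcal R_1$, with inverse $O(1/(1+|i-j|))$.

Give $\mathcal R_1'=\{v\in\mathcal R_1:\delta v\in\mathcal R\}$ the graph norm, and consider the equation
$$\delta v-\mathsf A\,(I+v)+(I+v)(A_0+a)=0,\qquad (v,a)\in\mathcal R_1'\oplus\mathcal R_0 .$$
It holds at $(v,a,\mathsf A)=(0,0,A_0)$. Its derivative in $(v,a)$ there is $\delta v-[A_0,v]+a$, which is an isomorphism onto $\mathcal R$. The implicit function theorem gives a small solution, holomorphic in $p$.

Put $\Phi=I+v$ and $\tilde A=A_0+a\in\mathcal R_0$. Along $xy=s$ we have $x\,d/dx=\delta$, so $\Phi$ transforms the system into the one with matrix $\tilde A$. Finally,
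$$x^{-J}\tilde A(x,y)\,x^J=\sum\tilde A_{ij}(xy)^j=\tilde A(1,s).$$
So we may take $R=\tilde A(1,s)-J$. ∎

**Proposition 6.2.** Every point $p_0=(0,c_0)$ has a neighborhood $\mathcal O$ such that $\mathcal U\cap\mathcal O$ and $\kappa|_{\mathcal O}$ are definable.

*Proof.* Put $p=(b,c)$. We take for $\mathcal O$ a small box whose closure lies in the domain of all the holomorphic functions of $p$ that occur.

Near each node, write $A(Q)\phi=\mathsf A(x,y,p)\,dx/x$, extending $\mathsf A$ holomorphically off the hypersurface $xy=s(b)$. Apply Lemma 6.1, rescaling enough that the charts at the nodes are disjoint and avoid $S$. Then remove the necks $\{|x|<1,|y|<1\}$ and the sections $S$ from $\mathcal X$. Over a small base, what remains is a topologically trivial family of bordered, punctured surfaces.

Use the points $(x,y)=(1,s)$ and $(s,1)$ of each neck as base points. If there is no node, use one holomorphic section that avoids $S$. Choose finitely many paths that generate the fundamental groupoid of the bordered central fiber on these base points, and move them continuously with $b$. The paths avoid the nodes and $S$, and their endpoints vary holomorphically. So their transport matrices are holomorphic in $p$ near $p_0$.

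For $b\in\mathbb B^*$, add one path across each neck:
$$x=e^{t\log s},\qquad 0\le t\le1,\qquad \arg s\in[0,2\pi).$$
By van Kampen's theorem, all these paths together generate the fundamental groupoid of $X_b\setminus S_b$. By Lemma 6.1, transport across a neck is
$$\Phi(s,1,p)\;s^J\;e^{\sqrt{-1}\,(\arg s)R}\;e^{(\log|s|)R}\;\Phi(1,s,p)^{-1}.\tag{6.1}$$
The monodromy around the neck is conjugate to $e^{2\pi\sqrt{-1}R}$. So if $p\in\mathcal U$, the matrix $R$ has real spectrum.

Let $\mathcal O'$ be the definable set of $p\in\mathcal O$ such that, at every node, $s\neq0$ and $R$ has real spectrum. We claim that (6.1) is definable on $\mathcal O'$. Since $R$ and $\arg s$ are bounded, only the factor $e^{lR}$ with $l=\log|s|$ needs an argument. Write $R=V(\Lambda+Z)V^{-1}$, where $\Lambda$ is real diagonal and $Z$ is nilpotent and commutes with $\Lambda$. Then
$$e^{lR}=V\,e^{l\Lambda}\sum_{k<m}\frac{(lZ)^k}{k!}\,V^{-1}.$$
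This describes the graph by an existential formula involving only polynomials and the real exponential, which proves the claim.

Finally, $p\in\mathcal U\cap\mathcal O$ if and only if $p\in\mathcal O'$ and there are positive definite Hermitian forms at the base points for which all the finitely many transport matrices are isometries. This is a definable condition. ∎

*Proof of Theorem B(1).* Fix $\Theta$ and a stable curve. For $\mathcal O$ as in Proposition 6.2, the sets
$$\{c:\ (b,c)\in\mathcal U\cap\mathcal O,\ \kappa(b,c)=\kappa\}$$
form a definable family indexed by $(b,\kappa)$. Each is finite, by Theorem B(2) applied to $(X_b,S_b)$. So their cardinalities are bounded.

By Proposition 5.2, unitary opers with $|\kappa|\le\Theta$ satisfy $|c|\le C(1+\Theta)$. Finitely many neighborhoods $\mathcal O$ cover the compact set $\{0\}\times\{|c|\le C(1+\Theta)\}$. After shrinking $\mathbb B$, they cover $\mathbb B\times\{|c|\le C(1+\Theta)\}$. This gives one bound valid for all $b\in\mathbb B^*$ and all $|\kappa|\le\Theta$. Finitely many such bases cover $\overline{\mathcal M}_{g,n}$. ∎

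## 7. Metrics and Toda systems

*Proof of Theorem A.* Let $F$ be a developing map of the metric. Then $q_1=-\frac12\{F,z\}$ is an $\mathfrak{sl}_2$-oper with local data $\kappa_j=(\alpha_j^2-1)/4$. Its monodromy is that of $F$, so it lies in $PSU(2)$. Two developing maps have the same Schwarzian exactly when they differ by a Möbius transformation. So distinct classes give distinct unitary opers. Apply Theorem B, with $N=3g-3+n$. ∎

The relation between Toda solutions and unitary opers is classical; see [SWX] for a recent global treatment in terms of integral curves. We give the argument in the form we need.

*Proof of Corollary D.* Let $\mathsf e_i,\mathsf f_i,\mathsf h_i$ be Chevalley generators, with simple roots $\mathsf a_i$ and $c_{ik}=\mathsf a_i(\mathsf h_k)$. Take $f=\sum\mathsf f_i$ and $\mathsf a_i(h)=1$. Use the Hermitian product on $\mathfrak g$ given by the compact real form, so that $\mathsf e_i^*=\mathsf f_i$. Let $\mathfrak b_+\supset\mathfrak n_+$ be the positive Borel subalgebra and its nilradical, and put $N_+=\exp\mathfrak n_+$.

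*Step 1: the oper of a solution.* Let $u$ be the Cartan-valued function with $\mathsf a_i(u)=u_i$. The equations (1.3) are the compatibility condition for
$$\partial\Psi=(f+\partial u)\Psi,\qquad\bar\partial\Psi=-\sum_ie^{u_i}\mathsf e_i\,\Psi .\tag{7.1}$$
A change of coordinate replaces $u$ by $u+h\log|\varphi'|^2$ and $\Psi$ by $\varphi'^{\,h}\Psi$. Differentiation shows that $\Psi^*e^{-u}\Psi$ is constant, and it does not depend on the coordinate. So (7.1) has unitary monodromy.

By the Drinfeld–Sokolov lemma [DS], [Fr, §4.2], there is a unique $N_+$-valued function $\nu$ such that $Y=\nu\Psi$ satisfies $\partial Y=A(q)Y$ for some $q$. Moreover, $q_i$ is a universal polynomial in the $\partial^ku$ with $k\ge1$. It is homogeneous of weight $d_i$ when $\partial^ku$ has weight $k$.

We have $\bar\partial Y=VY$ with $V\in\mathfrak n_+$, and compatibility reads
$$\sum_i\bar\partial q_i\,e_i=\partial V-[A(q),V].$$
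Suppose $V\not\equiv0$, and let $V_k$ be its nonzero component of lowest $\operatorname{ad}h$-degree. The terms of degree $k-1$ show that $[f,V_k]$ lies in $\ker(\operatorname{ad}e_1)\cap[f,\mathfrak g]=0$. This is impossible, because $\operatorname{ad}f$ is injective on $\mathfrak n_+$. So $V=0$ and $q$ is holomorphic. By the uniqueness of $\nu$, the function $q$ transforms by (1.2). It is therefore a unitary oper.

*Step 2: its local data.* Near $a_j$ write $u=2\gamma\log|z|+w$, where $\mathsf a_i(\gamma)=\gamma_{ji}$. The function $w$ is bounded and $\Delta w\in L^p$ for some $p>1$, so $w$ is continuous at $0$. By (1.3) and interior elliptic estimates, $w(r\zeta)-w(0)\to0$ in $C^\infty_{\rm loc}(\mathbb C\setminus\{0\})$ as $r\to0$. Hence
$$z^k\partial^ku\longrightarrow(-1)^{k-1}(k-1)!\,\gamma\qquad(z\to0).$$
So $z^{d_i}q_i$ tends to a fixed polynomial in $\gamma$ of degree at most $d_i$. Thus $q$ is Fuchsian, its local data are determined by the $\gamma_{ji}$, and $|\kappa|\le C(1+\max|\gamma_{ji}|)$.

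Define a *family* to be the set of all solutions with a given oper. Theorem B gives both bounds on the number of families.

*Step 3: description of a family.* Fix a $G$-valued fundamental solution $Y$ of its oper. For a member $u$ of the family, normalize a $G$-valued $\Psi$ by $\Psi\Psi^*=e^u$. Then
$$Y\,\mathsf P\,Y^*=\nu\,e^u\,\nu^*\tag{7.2}$$
for a unique point $\mathsf P=\mathsf g\mathsf g^*$, $\mathsf g\in G$, of the symmetric space. This point is fixed by the monodromy. By the Iwasawa decomposition, $\mathsf P$ determines $u$.

Conversely, let $\mathsf P=\mathsf g\mathsf g^*$ be fixed by the monodromy. Define $\nu$ and $u$ by (7.2), and put $\Psi=\nu^{-1}Y\mathsf g$. By (1.2), the $e^{u_i}|dz|^2$ are globally defined. We have
$$U:=\partial\Psi\,\Psi^{-1}\in f+\mathfrak b_+,\qquad V:=\bar\partial\Psi\,\Psi^{-1}\in\mathfrak n_+ .$$
Differentiating $\Psi\Psi^*=e^u$ gives $U=\partial u-e^uV^*e^{-u}$. Comparing triangular components yields (7.1), so $u$ solves the Toda equations.

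Any two choices of $\mathsf P$ are comparable as Hermitian forms. Taking corner principal minors of (7.2), in a root basis ordered by height, shows that the corresponding functions $u$ differ by a bounded amount. So $u$ has the required singularities. The family is therefore in bijection with the fixed set of the closure of the monodromy group, which is compact. ∎
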